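\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CLE}{CLE}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{Staggered quarks, loop ensembles and the continuum limit of two-dimensional QCD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Lattice quantum chromodynamics (QCD) weights a random non-abelian connection by the determinant of its Dirac operator. In two dimensions the continuum limit is classical for the connection alone, and for several abelian theories with matter.

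We establish the continuum limit for the gauge group $\SU(2)$ with massless staggered quarks, the interaction being switched on in a bounded region of the half-plane. The strength of the coupling and the number of flavours are arbitrary. After one scalar renormalization, the quark determinant converges in every $L^q$ to an explicit functional of the Yang--Mills field: the average of a product of Wilson loops over the conformal loop ensemble $\CLE_4$. The limit does not depend on the plaquette action and is conformally covariant. The proof applies the double-dimer correlators of Kenyon and Dub\'edat to connections with a random monodromy around every face.
\end{abstract}

\section{Introduction}

Lattice gauge theory \cite{Wil} assigns a random element of a compact group to each edge of a lattice. Matter fields interact with this connection. When they are fermions, integrating them out multiplies the law of the connection by the determinant of a discrete Dirac operator. A basic problem of constructive field theory is to show that the resulting measures converge as the mesh goes to zero.

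In two dimensions and without matter, the answer is well understood. The limit is the Yang--Mills field of Gross--King--Sengupta, Driver and L\'evy \cite{GKS,Dri,Lev}; see \cite{CS} for its universality. With matter, there are constructions for the abelian Higgs model \cite{BFS} (see also \cite{CC}) and for quantum electrodynamics \cite{WC,Ito}. For $\SU(2)$ with fermions, Klimek and Kondracki \cite{KK} sketched a construction based on Wilson loops. We know of no earlier proof that a non-abelian lattice gauge theory with dynamical quarks converges.

The difficulty lies in the determinant. It is a non-local function of a very rough connection, and it is typically as small as a positive power of the mesh. The diamagnetic inequality bounds it by its value at the trivial connection, which is of no help once that power has been divided out. In the abelian case one can exploit the Gaussian nature of the gauge field, and this is lost for $\SU(2)$.

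Our starting point comes from the dimer model. Kenyon \cite{KenDD} observed that the Kasteleyn determinant twisted by an $\SL_2$ connection is the expectation of a product of traces along double-dimer loops. Dub\'edat \cite{Dub} took a fixed finite set of punctures with unipotent monodromies, and identified the limit of this determinant with an isomonodromic $\tau$-function and with the same expectation for $\CLE_4$. This led to the convergence of the homotopy types of the loops \cite{BC,BW}, of their nesting field \cite{BI}, and recently of the loops as curves \cite{OA}.

In those works the connection is a probe used to study the loops. We use the loops to study the connection. The twisted Kasteleyn operator is one block of the staggered Dirac operator of lattice QCD \cite{Sus,DOR}. So we make every face a puncture, with the random monodromy prescribed by the gauge theory. Because the loops of one configuration do not cross, the gauge field can be integrated out exactly once they are given. The ultraviolet divergence then reduces to a single quantity, the total area enclosed by the loops. Loop expansions of bosonic matter go back to Symanzik (see \cite{KL}), but there the loops cross.

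Let $\sigma$ be a measure on the upper half-plane $\H$ with bounded density and compact support. In physical notation $d\sigma=\frac38g(x)^2dx$, where $g$ is the coupling constant. For $\delta\in\{2^{-k}:k\ge0\}$, let $U^\delta$ be the pure $\SU(2)$ gauge field on $\delta\Z^2\cap\H$ with coupling $\sigma$. The plaquette action may be Wilson's, the heat kernel, or any other satisfying \eqref{action} below. Let $W_\gamma$ be half the trace of the holonomy along a loop $\gamma$. An \emph{observable} $F$ is a continuous function of finitely many $W_\gamma$, where the $\gamma$'s are \emph{dyadic}, that is, drawn on one of these lattices. Lattice QCD with $N_f$ massless flavours is given by
\[
Z_\delta=\E|\Delta(U^\delta)|^{N_f},\qquad
\langle F\rangle_\delta=Z_\delta^{-1}\,\E\big(F(U^\delta)\,|\Delta(U^\delta)|^{N_f}\big),
\]
where $|\Delta(U)|^2$ is the normalized determinant of the staggered Dirac operator (Section \ref{S:dimers}). One staggered field carries two flavours; odd $N_f$ is the usual rooted prescription.

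For a simple loop $\ell$, write $[\ell]$ for its interior and $a_\ell=\sigma([\ell])$. Let $\mu_\delta$ be the expectation of $\sum_\ell a_\ell$ over the double-dimer loops. By \cite[Theorem 1]{BI}, $\mu_\delta=\pi^{-2}\sigma(\H)\log(1/\delta)+O(1)$. Let $\varphi$ be the centred version of $\sum_\ell a_\ell$ for nested $\CLE_4$ (Section \ref{S:cle}).

\begin{Thm}\label{T:main}
The fields $U^\delta$ can be coupled with the Yang--Mills field so that $W_\gamma(U^\delta)\to W_\gamma$ a.s.\ for every dyadic loop $\gamma$. In any such coupling,
\[
\lim_{\delta\searrow0}e^{\mu_\delta}\Delta(U^\delta)=\cD:=\E_{\CLE_4(\H)}\Big(e^{-\varphi}\prod_\ell e^{a_\ell}W_\ell\Big)
\]
in $L^q$ for every $q<\infty$. Moreover $\E\cD\ge1$.
\end{Thm}
The expectation defining $\cD$ is over the loops only, so $\cD$ is a function of the Yang--Mills field. It plays the part of the Polyakov--Wiegmann determinant \cite{PW}, whose usual definition requires a smooth connection.
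\begin{proof}
The coupling is constructed in Section \ref{S:gauge}. The rest is Lemmas \ref{L:cont} and \ref{L:conv}.
\end{proof}

\begin{Cor}\label{C:qcd}
For every $N_f>0$ and every observable $F$,
\[
e^{N_f\mu_\delta}Z_\delta\to Z:=\E|\cD|^{N_f}\in(0,\infty),\qquad
\langle F\rangle_\delta\to\langle F\rangle:=Z^{-1}\E\big(F|\cD|^{N_f}\big).
\]
The limits do not depend on the plaquette action. They are unchanged when $\sigma$ and the loops in $F$ are transported by a conformal map.
\end{Cor}
\begin{proof}
Convergence follows from Theorem \ref{T:main}, and $Z>0$ because $\E\cD\ge1$. The formula for $\cD$ makes sense in any simply connected proper domain. Its three ingredients, the Yang--Mills field, $\CLE_4$ and $\varphi$, are conformally covariant (Sections \ref{S:gauge} and \ref{S:cle}).
\end{proof}

Two effects of the quarks can be computed. The quark-number current is that of a free massless field, decoupled from the connection. The quarks also screen the area law $\E W_\gamma=e^{-a_\gamma}$ of the pure theory. Put $G(x,y)=\log|x-\bar y|-\log|x-y|$.

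\begin{Cor}\label{C:corr}
\begin{enumerate}
\item Let $f\in C_c^\infty(\H)$ be real, and let $\alpha^\delta$ be the $\mathrm U(1)$ connection with holonomy $\exp(i\int_pf)$ around each face $p$. Then
\[
Z_\delta^{-1}\E\big(F(U^\delta)|\Delta(\alpha^\delta U^\delta)|^{N_f}\big)\to\langle F\rangle\exp\Big(-\frac{N_f}{2\pi^2}\iint G(x,y)f(x)f(y)\,dx\,dy\Big).
\]
\item Let $\gamma$ be a simple dyadic loop. In the limiting theory with coupling $t\sigma$, as $t\searrow0$,
\[
e^{t\sigma([\gamma])}\langle W_\gamma\rangle=1+\frac{2N_f\,t^2}{3\pi^2}\iint_{[\gamma]^2}G\,d\sigma\,d\sigma+o(t^2).
\]
\end{enumerate}
\end{Cor}
\begin{proof}
See Sections \ref{S:current} and \ref{S:screen}.
\end{proof}

The scope of these results is as follows.
\begin{enumerate}
\item The loop expansion requires rank $2$ and an operator that exchanges the two sublattices. We do not treat other gauge groups or a quark mass.
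\item We remove the lattice cutoff and keep $\sigma$ compactly supported. We make no claim about the infinite volume limit, a mass gap, or quark observables other than the current.
\item We use the curve convergence theorem of the preprint \cite{OA}, stated in Section \ref{S:cle}. The uniform $L^q$ bounds on $e^{\mu_\delta}\Delta(U^\delta)$ do not depend on it.
\end{enumerate}

Section 2 defines the models and states the results that we import. Section 3 constructs $\cD$ and proves convergence. Section 4 proves Corollary \ref{C:corr}. The estimates on double dimers used along the way are proved in Section 5.

\section{Background and notations}

Constants $C$ may change from line to line. They may depend on $\sigma$ and on the action, but not on $\delta$. After a dyadic dilation we may assume that $\sigma$ is supported in a rectangle $Q\subset\{\Im z\ge2\}$ with integer corners.

\subsection{Staggered quarks and double dimers}\label{S:dimers}

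A connection assigns a $2\times2$ matrix $U_{xy}=U_{yx}^{-1}$ to each oriented edge of $\delta\Z^2\cap\H$. Our connections equal $\Id$ on all but finitely many edges. The massless staggered Dirac operator is
\[
(\mathsf D_U\psi)(x)=\sum_{y\sim x}\epsilon_{xy}U_{xy}\psi(y),
\]
where $\epsilon_{yx}=-\epsilon_{xy}$, with $\epsilon_{xy}=1$ on rightward edges and $\epsilon_{xy}=(-1)^{\Re x/\delta}$ on upward edges. Colour the vertices black and white, and let $\K_U$ be the block of $\mathsf D_U$ with white rows and black columns. For unitary $U$ the other block is $-\K_U^*$. Hence $\det\mathsf D_U=|\det\K_U|^2$ on a finite balanced subgraph.

The signs $\K(w,b)=\epsilon_{wb}$ multiply to $-1$ around each face, so $\K$ is a Kasteleyn matrix. Along an exhaustion of $\H$ by Temperleyan domains its inverses converge to a kernel $\K^{-1}$ with $|\K^{-1}(b,w)|\le C\delta/|b-w|$. The uniform perfect matchings converge to a determinantal process of edges $e=(wb)$, with kernel
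\begin{equation}\label{kernel}
\cK(e,e')=\K(w,b)\K^{-1}(b,w'),\qquad|\cK(e,e')|\le C\,\mathsf k(e,e'),\qquad \mathsf k(e,e'):=(1+|e-e'|^2/\delta^2)^{-1/2}.
\end{equation}
Here edges are identified with their midpoints; see \cite{KenCI} and \cite[Section 5.4]{Dub}. We set
\[
\Delta(U)=\det\big(\K_U(\K^{-1}\oplus\K^{-1})\big).
\]
This is the determinant of a finite rank perturbation of the identity. For unitary $U$, $|\Delta(U)|^2$ is the limit of $\det\mathsf D_U/\det\mathsf D_{\Id}$ along the exhaustion.

Let $\m_1,\m_2$ be independent matchings. Their union a.s.\ consists of doubled edges and a set $\Gamma^\delta$ of disjoint finite simple loops. For an $\SL_2(\mathbb C)$ connection $U$ and a scalar connection $\alpha$, both trivial off a finite set,
\begin{equation}\label{kenyon}
\Delta(\alpha U)=\E\Big(\prod_{(wb)\in\m_1}\alpha_{wb}\prod_{(wb)\in\m_2}\alpha_{wb}\prod_{\ell\in\Gamma^\delta}W_\ell(U)\Big).
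\end{equation}
This is Kenyon's identity with edge weights $\alpha$ \cite{KenDD}. The passage to the half-plane is in \cite[Section 5.4]{Dub}.

Let $h^\delta_1,h^\delta_2$ be the centred height functions of the matchings, viewed as functions on $\H$ that are constant on faces. Then
\begin{equation}\label{height}
h^\delta:=h_1^\delta-h_2^\delta=\sum_{\ell\in\Gamma^\delta}\xi_\ell\ind_{[\ell]},
\end{equation}
where, given $\Gamma^\delta$, the $\xi_\ell$ are independent fair signs. Across an edge $e$, $h^\delta$ changes by $\pm(\ind_{e\in\m_1}-\ind_{e\in\m_2})$. Tested against functions in $C_c^\infty(\H)$, each $h_i^\delta$ converges in law to the Gaussian field with covariance $G/(2\pi^2)$ (\cite{KenGFF}; see \cite[Section 2]{BI} for the half-plane). This last fact is used only in Section \ref{S:current}.

\subsection{Gauge fields}\label{S:gauge}

Let $\psi_n$ be the character of the $n$-dimensional irreducible representation of $\SU(2)$, divided by $n$. Thus $w:=\psi_2=\frac12\Tr$. Put $\hat\nu(n)=\int\psi_n\,d\nu$ and $\lambda_n=(n^2-1)/3$. A \emph{plaquette action} is a family $(\nu_s)_{s\ge0}$ of conjugation invariant probability measures on $\SU(2)$ such that
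\begin{equation}\label{action}
\int(1-w)\,d\nu_s=s+O(s^2),\qquad\int(1-w)^2\,d\nu_s=O(s^2).
\end{equation}
In particular $\nu_0$ is the point mass at $\Id$. Examples are the Wilson action $d\nu_s\propto e^{3w(g)/(2s)}dg$ and the heat kernel $\hat\nu_s(n)=e^{-s\lambda_n}$.

As a polynomial in $w\in[-1,1]$, $\psi_n$ has degree $n-1$, is bounded by $1$, and has derivative $\lambda_n$ at $1$. By Markov's inequality its second derivative is at most $n^4$ in modulus. So there is $\eps_0>0$ such that
\begin{equation}\label{fourier}
\hat\nu_s(n)=\exp\big(-s\lambda_n+O(s^2n^4)\big)\qquad\text{whenever }sn^2\le\eps_0.
\end{equation}

The field $U^\delta$ is defined in axial gauge. It equals $\Id$ on vertical edges and on all edges above $Q$. The plaquette variables $U_{\mathrm{bottom}(p)}U_{\mathrm{top}(p)}^{-1}$ are independent, with laws $\nu_{\sigma(p)}$. We use the same gauge for $\alpha^\delta$.

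We recall the standard description of its holonomies \cite{Dri,Lev}. Take a finite connected graph drawn on the lattice. Its fundamental group has a free basis of lassos, one around each bounded face $\mathsf f$. Up to a simultaneous conjugation their holonomies are independent, and the law attached to $\mathsf f$ is the convolution of the $\nu_{\sigma(p)}$, $p\subset\mathsf f$. The \emph{Yang--Mills field} is defined on piecewise analytic loops by the same rule, with the heat kernel at time $\sigma(\mathsf f)$. Only the topology of the graph and the masses of its faces enter, so this field is conformally covariant.

By \eqref{fourier}, $\prod_{p\subset\mathsf f}\hat\nu_{\sigma(p)}(n)\to e^{-\sigma(\mathsf f)\lambda_n}$ for each $n$. Hence the countable family $(W_\gamma(U^\delta))_{\gamma\text{ dyadic}}$ converges in law, and Skorokhod's theorem gives the coupling in Theorem \ref{T:main}.

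Suppose a simple lattice loop $\gamma'$ surrounds another one, $\gamma$. Up to conjugation, their holonomies differ by an independent factor $g$ associated with the annulus between them. We have $|w(g'g)-w(g')|^2\le2(1-w(g))$ for all $g'$, and $\E(1-w(g))\le C(a_{\gamma'}-a_\gamma)$. Therefore
\begin{equation}\label{annulus}
\E\big(W_{\gamma'}(U^\delta)-W_\gamma(U^\delta)\big)^2\le C(a_{\gamma'}-a_\gamma).
\end{equation}
Write $V_\gamma=e^{a_\gamma}W_\gamma$. For the Yang--Mills field, $\E(V_{\gamma'}V_\gamma)=\E V_\gamma^2$. Since $w^2=\frac14+\frac34\psi_3$, this gives
\begin{equation}\label{mart}
\E(V_{\gamma'}-V_\gamma)^2=v(a_{\gamma'})-v(a_\gamma),\qquad v(a)=\tfrac14e^{2a}+\tfrac34e^{-2a/3}.
\end{equation}
For an arbitrary Jordan loop $\ell$ we can thus define $V_\ell=e^{a_\ell}W_\ell$ as the $L^2$ limit of $V_\gamma$, where $\gamma$ runs through simple dyadic loops exhausting $[\ell]$. Formula \eqref{mart} still holds for $\gamma'=\ell$. To get a version that is jointly measurable in $\ell$ and the field, enumerate the simple dyadic loops, let $\gamma_j$ be the first one in $[\ell]$ with $a_\ell-a_{\gamma_j}\le4^{-j}$, and take the a.s.\ limit.

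\subsection{$\CLE_4$ and the free field}\label{S:cle}

Let $\Gamma$ be a nested $\CLE_4$ in $\H$ \cite{SW}. Its law is conformally invariant. Its loops are disjoint Jordan loops in $\H$. A given point a.s.\ lies on none of them, so they have zero area. In this subsection, distances are measured after mapping $\H$ conformally onto the unit disc. For each $\eps>0$, finitely many loops have diameter greater than $\eps$.

The main theorem of \cite{OA}, combined with Skorokhod's theorem, reads as follows.
\begin{quote}
(CV) The ensembles $\Gamma^\delta$ and $\Gamma$ can be coupled so that a.s.\ there are numbers $\eps_\delta\to0$ and partial bijections between $\Gamma^\delta$ and $\Gamma$ with two properties. Every loop of diameter greater than $\eps_\delta$ is matched. Matched loops are within uniform distance $\eps_\delta$, up to reparameterization.
\end{quote}
We work in such a coupling, independent of all the gauge fields, and write $\ell^\delta$ for the partner of $\ell\in\Gamma$. Winding numbers are stable under uniform convergence. So for small $\delta$, $[\ell^\delta]$ contains any given compact subset of $[\ell]$ and avoids any given compact subset of the exterior of $\ell$. In particular $a_{\ell^\delta}\to a_\ell$. Let $N^\delta_{xy}$ and $N_{xy}$ count the loops surrounding both $x$ and $y$. Then $N^\delta_{xy}\to N_{xy}$ a.s.\ for fixed $x\ne y$.

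With independent fair signs, $h=\sum_{\ell\in\Gamma}\xi_\ell\ind_{[\ell]}$ is a Gaussian free field with covariance $\E N_{xy}=G(x,y)/\pi^2$, and $\Gamma$ is a measurable function of $h$. This is the Miller--Sheffield coupling; see \cite{ASW}.

A dyadic square has \emph{level} $k$ if its side is $2^{-k}$. Let $h_{(k)}(z)$ be the average of $h$ over the square of level $k$ containing $z$. Let $N_{(k)}(z)$ be the average of $N_{xy}$ over $x,y$ in that square, so that $N_{(k)}=\E(h_{(k)}^2|\Gamma)$. The integrals $\int(h_{(k)}^2-\E h_{(k)}^2)\,d\sigma$ converge in $L^2$ to the Wick square $\int{:}h^2{:}\,d\sigma$, which is conformally covariant. We define
\begin{equation}\label{phi}
\varphi=\E\Big(\int{:}h^2{:}\,d\sigma\;\Big|\;\Gamma\Big)=\lim_{k\to\infty}\varphi_k,\qquad\varphi_k=\int(N_{(k)}-\E N_{(k)})\,d\sigma.
\end{equation}
This is a form of the nesting field of \cite{MWW}. The idea of studying that field through the square of the height function is due to Basok and Izyurov \cite{BI}. The lattice counterpart is
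\[
\varphi^\delta=\sum_{\ell\in\Gamma^\delta}a_\ell-\mu_\delta.
\]
The sum has finitely many nonzero terms, because a loop with $a_\ell>0$ must cross one of finitely many cuts from $Q$ to $\R$.

\section{Convergence}

For a finite set of loops $\cF$, put $M(\cF)=\prod_{\ell\in\cF}V_\ell$. Loops with $a_\ell=0$ have $V_\ell=1$ and can be ignored. By \eqref{kenyon},
\begin{equation}\label{X}
e^{\mu_\delta}\Delta(U^\delta)=\E_{\rm loops}(X_\delta),\qquad X_\delta=e^{-\varphi^\delta}M(\Gamma^\delta).
\end{equation}
We prove convergence of $X_\delta$ itself, before averaging over the loops. Moments of $\Delta$ would involve several independent ensembles that cross each other. Moments of $X_\delta$ involve only one.

\subsection{Integrating out the gauge field}

Let $d_\ell$ be the depth of $\ell$ in its ensemble, outermost loops having depth $1$. For a subset $\cF$ of the ensemble, set
\[
\Lambda(\cF)=\sum_{\ell\in\cF}d_\ell^4a_\ell^2,\qquad\Theta(\cF)=\sum_{\ell\in\cF}a_\ell\min(1,d_\ell^4a_\ell).
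\]
We write $\E_g$ for expectation over the gauge field, the loops being fixed.

\begin{Lem}\label{L:gauge}
Let $\cF$ be a finite subset of $\Gamma^\delta$, with the field $U^\delta$, or of $\Gamma$, with the Yang--Mills field.
\begin{enumerate}
\item For even $q$, $\E_gM(\cF)^q\le e^{C_q\Theta(\cF)}$.
\item $\E_g(M(\cF)-1)^2\le C\Lambda(\cF)e^{C\Theta(\cF)}$.
\item For the Yang--Mills field, $\E_gM(\cF)\ge1$.
\end{enumerate}
\end{Lem}
\begin{proof}
We use Migdal's character expansion \cite{Mig}, read as a Markov chain on representations (compare \cite{Bia}). The Clebsch--Gordan rule says that
\[
w\psi_n=\sum_{n'}P(n,n')\psi_{n'},\qquad P(n,n\pm1)=\frac{n\pm1}{2n}.
\]
Here $P$ is a Markov kernel on $\{1,2,\dots\}$, and a direct computation gives
\begin{equation}\label{drift}
\sum_{n'}P(n,n')\lambda_{n'}=\lambda_n+1.
\end{equation}
Fix an integer $q\ge1$. Label the components of the complement of $\cF$ from the outside in. The outer component has label $1$. If the label just outside $\ell$ is $n_\ell^-$, draw the label $n_\ell$ just inside from $P^q(n_\ell^-,\cdot)$, independently for different loops. Then $n_\ell\le1+qd_\ell$. Let $n(p)$ be the label at the face $p$, and let $\mathbf E$ denote expectation over the labels. On the lattice,
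\begin{equation}\label{migdal}
\E_g\prod_{\ell\in\cF}W_\ell^q=\mathbf E\prod_p\hat\nu_{\sigma(p)}(n(p)).
\end{equation}
To see this, let $g_\ell$ be the holonomy of $\ell$. Let $A_\ell(n)$ be the expectation of $\psi_n(g_\ell)\prod W_{\ell'}^q$, the product being over $\ell$ and the loops of $\cF$ inside it. Up to conjugation, $g_\ell$ is a product of independent conjugation invariant factors. There is one for each child $\ell'$ of $\ell$ in $\cF$, and one for each face $p$ between $\ell$ and its children. Schur's lemma gives
\[
A_\ell(n)=\sum_{n'}P^q(n,n')\prod_p\hat\nu_{\sigma(p)}(n')\prod_{\ell'}A_{\ell'}(n').
\]
The left side of \eqref{migdal} is the product of the $A_\ell(1)$ over the outermost loops of $\cF$, and \eqref{migdal} follows.

Put $\eta_\ell=\lambda_{n_\ell}-\lambda_{n_\ell^-}-q$. Telescoping gives $\sum_p\sigma(p)\lambda_{n(p)}=\sum_\ell a_\ell(q+\eta_\ell)$. Choose $\eps_q\in(0,1)$ with $4q^2\eps_q\le\eps_0$, and assume for now that
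\begin{equation}\label{small}
d_\ell^2a_\ell\le\eps_q\qquad\text{for all }\ell\in\cF.
\end{equation}
Then \eqref{fourier} applies to every face inside a loop of $\cF$, and the other faces contribute a factor $1$. The faces whose innermost loop is $\ell$ satisfy $\sum\sigma(p)^2\le a_\ell^2$. Hence
\begin{equation}\label{labels}
\E_gM(\cF)^q=e^{O_q(\Lambda(\cF))}\;\mathbf E\exp\Big(-\sum_{\ell\in\cF}a_\ell\eta_\ell\Big).
\end{equation}
For the Yang--Mills field, \eqref{labels} holds with no error term and without \eqref{small}. For dyadic loops this is the same computation. For Jordan loops it follows by approximation from inside, which eventually preserves the nesting.

Reveal the labels one at a time, parents before children. By \eqref{drift} the $\eta_\ell$ are martingale differences, and $|\eta_\ell|\le C_qd_\ell$. By the Jensen and Azuma--Hoeffding inequalities, the last expectation in \eqref{labels} lies between $1$ and $\exp(C_q\sum d_\ell^2a_\ell^2)$. This proves (3), and shows that under \eqref{small}
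\begin{equation}\label{twosided}
\big|\log\E_gM(\cF)^q\big|\le C_q\Lambda(\cF).
\end{equation}

For (1), apply \eqref{twosided} to the set of loops with $d_\ell^4a_\ell\le\eps_q$, on which $\Lambda=\Theta$. Each remaining loop satisfies $V_\ell^q\le e^{qa_\ell}$ and $a_\ell\le\eps_q^{-1}a_\ell\min(1,d_\ell^4a_\ell)$.

For (2), suppose first that $\Lambda(\cF)\le\min(\eps_1,\eps_2)^2$. Then \eqref{small} holds for $q=1,2$; expand the square and use \eqref{twosided}. Otherwise $\Lambda(\cF)$ is bounded below, and (2) follows from (1).
\end{proof}

\subsection{The continuum determinant}

Lemmas \ref{L:N}, \ref{L:Theta} and \ref{L:area} below provide the following facts. For all $s>0$ and $q<\infty$,
\begin{gather}
\sup_\delta\E\big(e^{s\Theta(\Gamma^\delta)}+e^{-s\varphi^\delta}\big)<\infty,\qquad\E\big(e^{s\Theta(\Gamma)}+e^{-s\varphi}\big)<\infty,\label{expmom}\\
\Lambda(\Gamma^\delta)\to\Lambda(\Gamma)\quad\text{and}\quad\varphi^\delta\to\varphi\qquad\text{in }L^q.\label{loopconv}
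\end{gather}

\begin{Lem}\label{L:cont}
For almost every $\Gamma$, as finite sets $\cF$ increase to $\Gamma$, $M(\cF)$ converges in every $L^q$ of the Yang--Mills field. The limit $M(\Gamma)$ does not depend on the exhaustion. Lemma \ref{L:gauge} extends to infinite subsets of $\Gamma$. The variable $X=e^{-\varphi}M(\Gamma)$ has all moments, and $\cD=\E_{\rm loops}(X)$ satisfies $\E\cD\ge1$.
\end{Lem}
\begin{proof}
Almost surely $\Theta(\Gamma)$ and $\Lambda(\Gamma)$ are finite. For finite $\cF\subset\cF'$,
\[
M(\cF')-M(\cF)=M(\cF)\big(M(\cF'\setminus\cF)-1\big).
\]
By Lemma \ref{L:gauge} and Cauchy--Schwarz, the $L^1$ norm of this difference is at most $Ce^{C\Theta(\Gamma)}\Lambda(\Gamma\setminus\cF)^{1/2}$, which tends to $0$. Lemma \ref{L:gauge}(1) upgrades the convergence to every $L^q$. The same argument applies to any subset of $\Gamma$, and the three bounds pass to the limit.

For even $q$ we get $\E X^q\le\E e^{-q\varphi+C_q\Theta(\Gamma)}$, which is finite by \eqref{expmom}. Finally $\E X\ge\E e^{-\varphi}\ge1$, by Lemma \ref{L:gauge}(3) and $\E\varphi=0$.
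\end{proof}

\subsection{The small mesh limit}

\begin{Lem}\label{L:conv}
For every $q<\infty$, $X_\delta\to X$ in $L^q$. Consequently $e^{\mu_\delta}\Delta(U^\delta)\to\cD$ in $L^q$.
\end{Lem}
\begin{proof}
For even $q$, Lemma \ref{L:gauge}(1) and \eqref{expmom} give
\[
\sup_\delta\E X_\delta^q\le\sup_\delta\E e^{-q\varphi^\delta+C_q\Theta(\Gamma^\delta)}<\infty.
\]
So it is enough to prove convergence in probability. By \eqref{loopconv}, this reduces to $M(\Gamma^\delta)\to M(\Gamma)$.

\emph{Large loops.} Condition on all the loop ensembles, and fix $\ell\in\Gamma$ and $\eps>0$. Choose a simple dyadic loop $\gamma\subset[\ell]$ with $a_\ell-a_\gamma<\eps$. For small $\delta$, the loop $\ell^\delta$ surrounds $\gamma$ and $a_{\ell^\delta}-a_\gamma<\eps$. By \eqref{annulus} and \eqref{mart}, both $W_{\ell^\delta}(U^\delta)-W_\gamma(U^\delta)$ and $W_\ell-W_\gamma$ are $O(\sqrt\eps)$ in $L^2$. Also $W_\gamma(U^\delta)\to W_\gamma$. Since $\eps$ is arbitrary, $V_{\ell^\delta}(U^\delta)\to V_\ell$ in probability.

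Let $\cF_j$ consist of the $j$ loops of $\Gamma$ of largest diameter in the disc, and let $\cF_j^\delta$ consist of their partners. We have shown that $M(\cF_j^\delta)\to M(\cF_j)$ in probability for each $j$.

\emph{Small loops.} If $\ell'$ surrounds $\ell$, then $\ell'^\delta$ surrounds $\ell^\delta$ for small $\delta$. Hence $\liminf d_{\ell^\delta}\ge d_\ell$, and $\liminf\Lambda(\cF_j^\delta)\ge\Lambda(\cF_j)$. With \eqref{loopconv} this gives
\[
\Lambda(\Gamma^\delta\setminus\cF_j^\delta)\le\Lambda(\Gamma\setminus\cF_j)+o(1)\qquad\text{in probability.}
\]
Since $\Theta\le\Lambda$, Lemma \ref{L:gauge}(2) shows that $M(\Gamma^\delta\setminus\cF_j^\delta)\to1$ in probability, as $\delta\searrow0$ and then $j\to\infty$. By Lemma \ref{L:cont}, $M(\cF_j)\to M(\Gamma)$. This proves the first assertion.

The second follows from \eqref{X}, since averaging over the loops is a contraction of $L^q$.
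\end{proof}

\section{Quark correlators via $\CLE_4$}

\subsection{The quark-number current}\label{S:current}

\begin{proof}[Proof of Corollary \ref{C:corr}(1)]
By the discrete Stokes formula, $\prod_{(wb)\in\m_j}\alpha^\delta_{wb}$ equals $\exp(\pm i\int fh_j^\delta)$ times a deterministic phase. The sign is fixed by the orientation conventions and plays no role. Put $\mathcal N_\delta=\int f(h_1^\delta+h_2^\delta)$. Then \eqref{kenyon} gives
\[
e^{\mu_\delta}|\Delta(\alpha^\delta U^\delta)|=\big|\E_{\rm loops}(e^{\pm i\mathcal N_\delta}X_\delta)\big|.
\]
We claim that $(\Gamma^\delta,\mathcal N_\delta)$ converges in law to $(\Gamma,\mathcal N)$, where $\mathcal N$ is a centred Gaussian variable of variance $\pi^{-2}\iint Gff$, independent of $\Gamma$.

Let $u\in C_c^\infty(\H)$. Under (CV), $\int_{[\ell^\delta]}u\to\int_{[\ell]}u$ for each $\ell$. The sum of the squares of these numbers over $\Gamma^\delta$ is $\iint u(x)u(y)N^\delta_{xy}$. It converges to the corresponding sum over $\Gamma$ by Lemma \ref{L:N}, in which $Q$ may be any compact rectangle in $\H$. So these sequences converge in $\ell^2$, in probability. By \eqref{height}, $(\Gamma^\delta,h^\delta)$ converges in law to $(\Gamma,h)$, the fields being tested against a countable dense family of functions $u$.

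Now $h_1^\delta$ and $h_2^\delta$ converge to independent Gaussian fields with the same law, whose sum and difference are independent. So in any subsequential limit $(\Gamma,h,\mathcal N)$, the variable $\mathcal N$ has the stated law and is independent of $h$. As $\Gamma$ is a function of $h$, the claim follows.

Choose the coupling (CV) so that also $\mathcal N_\delta\to\mathcal N$ a.s. By Lemma \ref{L:conv}, $\E_{\rm loops}(e^{\pm i\mathcal N_\delta}X_\delta)\to\cD\,\E e^{i\mathcal N}$ in every $L^q$. Take the $N_f$-th power of the modulus, multiply by $F$, and use Corollary \ref{C:qcd}.
\end{proof}

\subsection{Screening}\label{S:screen}

\begin{proof}[Proof of Corollary \ref{C:corr}(2)]
The quantities $a_\ell,\varphi,\Lambda,\Theta$ refer to $\sigma$, while $V_\ell,M,\cD$ refer to $t\sigma$, with $t\le1$. Put $Y=V_\gamma-1$, so that $\E Y=0$. By the Gaussian bounds on the heat kernel, $V_\ell-1=O(t)$ in every $L^q$, for each loop $\ell$. Lemmas \ref{L:gauge} and \ref{L:cont} give
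\begin{equation}\label{weak}
\E_g(M(\cF)-1)^2\le Ct^2\Lambda(\cF)e^{C\Theta(\Gamma)}\qquad\text{for all }\cF\subset\Gamma.
\end{equation}
We have $\cD=\E_{\rm loops}(e^{-t\varphi}M(\Gamma))$ and $|e^{-t\varphi}-1|\le t|\varphi|(1+e^{-\varphi})$. By \eqref{expmom} and \eqref{loopconv}, it follows that $\|\cD-1\|_2=O(t)$. Lemma \ref{L:gauge}(1) likewise gives $\|\cD\|_q=O(1)$ for all $q$.

We first show that for every Jordan loop $\ell$,
\begin{equation}\label{cov}
t^{-2}\,\E_g\big((V_\ell-1)Y\big)\to\tfrac23\,\sigma([\ell]\cap[\gamma])^2.
\end{equation}
Suppose $\ell$ is dyadic, and write both holonomies as words in the lassos of a finite graph. To first order in $\sqrt t$ the group is abelian. So $(1-W_\ell)/t$ and $(1-W_\gamma)/t$ converge jointly in law to $|\sum_{\mathsf f\subset[\ell]}B_{\mathsf f}|^2$ and $|\sum_{\mathsf f\subset[\gamma]}B_{\mathsf f}|^2$. Here the $B_{\mathsf f}$ are independent isotropic Gaussian vectors in $\R^3$ with $\E|B_{\mathsf f}|^2=\sigma(\mathsf f)$. All moments are bounded, and the covariance of the limits is the right side of \eqref{cov}. For general $\ell$, take a simple dyadic loop $\gamma'\subset[\ell]$. Since $v'(a)=O(a)$, \eqref{mart} gives $\|V_\ell-V_{\gamma'}\|_2\le Ct(a_\ell-a_{\gamma'})^{1/2}$. Letting $\gamma'$ exhaust $[\ell]$ proves \eqref{cov}.

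Fix $\Gamma$. For finite $\cF$ we have $M(\cF)-1=\sum_{\ell\in\cF}(V_\ell-1)+O(t^2)$ in $L^2$, and $|M(\cF)|\le1+O(t)$. Applying \eqref{weak} to $\Gamma\setminus\cF$ and letting $\cF$ increase, we obtain
\[
t^{-2}\,\E_g\big(M(\Gamma)Y\big)\to\frac23\sum_{\ell\in\Gamma}\sigma([\ell]\cap[\gamma])^2=\frac23\iint_{[\gamma]^2}N_{xy}\,d\sigma\,d\sigma.
\]
Multiply by $e^{-t\varphi}$ and average over $\Gamma$. Dominated convergence, justified by \eqref{weak}, gives
\[
t^{-2}\,\E(\cD Y)\to\frac2{3\pi^2}\iint_{[\gamma]^2}G\,d\sigma\,d\sigma.
\]
Finally write $|\cD|^{N_f}=1+N_f(\cD-1)+\mathcal R$, where $|\mathcal R|\le C|\cD-1|^2(1+|\cD-1|^{N_f})$. Interpolation between $L^2$ and $L^{12}$ gives $\|\cD-1\|_3=O(t^{3/5})$. By H\"older's inequality, $\E|\mathcal RY|=O(t^{11/5})$. Since $Z\to1$, we conclude that $\langle Y\rangle=N_f\E(\cD Y)+o(t^2)$.
\end{proof}

\section{Technical results}

It remains to prove \eqref{expmom} and \eqref{loopconv}. These statements concern the loops alone.

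\subsection{Loops around two points}

Put $L_{xy}=1+\log^+(1/|x-y|)$. We shall twice use the following consequence of \eqref{kernel}. Take two dual paths of length $O(r)$ that start at distance $\rho$ from each other. Suppose that the lower one runs straight down and the upper one straight up. Then, summing over the edges $e$ and $e'$ that they respectively cross,
\begin{equation}\label{HS}
\sum_{e,e'}\mathsf k(e,e')^2\le C\sum_{1\le i,j\le Cr/\delta}\frac{\delta^2}{(\rho+(i+j)\delta)^2}\le C\big(1+\log^+(r/\rho)\big).
\end{equation}

\begin{Lem}\label{L:N}
For distinct $x,y\in Q$, $s>0$ and $q\ge1$,
\[
\E e^{sN^\delta_{xy}}\le\exp\big(C(e^s-1)L_{xy}\big),\qquad\|N_{xy}^\delta\|_q\le CqL_{xy}.
\]
The same bounds hold for $N_{xy}$. Under (CV), $N^\delta\to N$ in $L^q(\P\otimes dx\,dy)$ on $Q^2$, and $\Lambda(\Gamma^\delta)\to\Lambda(\Gamma)$ in $L^q$.
\end{Lem}
\begin{proof}
We use the two-puncture unipotent correlator of \cite{KenDD,Dub}. Assume $\Im x\le\Im y$. Draw a cut from the face of $x$ straight down to $\R$. Draw a second cut from the face of $y$ straight up, then around $Q$ at distance $1$, and down to $\R$. Put the monodromies $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)$ on these cuts. A simple loop has trace $2+u^2$ if it surrounds both points, and trace $2$ otherwise. By \eqref{kenyon} and a Schur complement,
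\[
\E(1+u^2/2)^{N^\delta_{xy}}=\det(\Id-u^2B_{12}B_{21})\le\exp\big(u^2\|B_{12}\|_{\rm HS}\|B_{21}\|_{\rm HS}\big).
\]
Here $B_{ij}$ has entries $\pm\cK(e,e')$, where $e$ crosses cut $i$ and $e'$ crosses cut $j$. By \eqref{HS}, $\|B_{ij}\|_{\rm HS}^2\le CL_{xy}$; the part of the second cut that goes around $Q$ contributes $O(1)$. This is the first bound. Taking $s=1/L_{xy}$ gives the second.

Fatou's lemma transfers both bounds to $N_{xy}$. All powers of $L$ are integrable on $Q^2$, so the a.e.\ convergence $N^\delta\to N$ holds in every $L^q$. Finally, the loops around both $x$ and $y$ have depths $1,\dots,N_{xy}$. Therefore $\Lambda(\Gamma)=\iint\sum_{k\le N_{xy}}k^4\,d\sigma\,d\sigma$, and likewise on the lattice.
\end{proof}

\begin{Lem}\label{L:Theta}
For every $s>0$, $\sup_\delta\E e^{s\Theta(\Gamma^\delta)}<\infty$ and $\E e^{s\Theta(\Gamma)}<\infty$.
\end{Lem}
\begin{proof}
The argument is the same for both ensembles. The loop of depth $k$ around $x$ has mass $a_k(x)=\sigma\{y:N_{xy}\ge k\}$. Hence
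\[
\Theta=\int\theta(x)\,d\sigma(x),\qquad\theta(x)=\sum_{k\ge1}\min(1,k^4a_k(x)).
\]
We have $a_k(x)\le Ck^{-6}+b_k$, where $b_k=\sigma\{y:|x-y|\ge k^{-3},\ N_{xy}\ge k\}$. Lemma \ref{L:N} with parameter $s+1$ gives $\E b_k\le C_sk^{C_s}e^{-(s+1)k}$. So $H=\sum_kk^4e^{sk}b_k$ satisfies $\E H\le C_s$. Moreover
\[
\theta(x)\le C+\sum_k\min(1,He^{-sk})\le C_s+s^{-1}\log(1+H).
\]
Thus $\E e^{s\theta(x)}\le C_s$ for every $s$, uniformly in $x\in Q$ and $\delta$. Jensen's inequality for $\sigma/\sigma(\H)$ completes the proof.
\end{proof}

\subsection{The square of the height function}

In this subsection $h=h^\delta$ and $\delta=2^{-k_\delta}$. For $0\le k\le k_\delta$, define the averages $h_{(k)}$ as in Section \ref{S:cle}, and put
\[
S_k=\int(h_{(k)}^2-\E h_{(k)}^2)\,d\sigma.
\]
The next lemma replaces Gaussian hypercontractivity.

\begin{Lem}\label{L:wick}
For $1\le k\le k_\delta$ and $q\ge2$, $\|S_k-S_{k-1}\|_q\le Cq^C2^{-k/36}$.
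\end{Lem}
\begin{proof}
Let $J\subset Q$ be a dyadic square of level between $1$ and $k_\delta$, with side $r_J$ and parent $\hat J$. Let $\zeta_J$ be the average of $h$ over $J$ minus its average over $\hat J$. We estimate these variables one at a time, then sums of them over many boxes, and then $S_k-S_{k-1}$.

\textbf{First step.} The variable $\zeta_J$ is a bounded combination of differences between the averages of $h$ over two adjacent children of $\hat J$. Averaging over straight dual paths between them, we get
\[
\zeta_J=\sum_ef_J(e)(\ind_{e\in\m_1}-\ind_{e\in\m_2}),\qquad|f_J|\le Cu_J,\qquad u_J:=\frac\delta{r_J}\ind_{\operatorname{int}\hat J}.
\]
We claim that
\begin{equation}\label{var}
\E\zeta_J^2\le C.
\end{equation}
Take two horizontally adjacent children, of side $r$; the vertical case is the same after a rotation. The second moment of the difference of their averages is the mean of
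\[
\E\big((h(x+r)-h(x))(h(x'+r)-h(x'))\big)
\]
over $x,x'$ in the left one. Suppose $\Im x\le\Im x'$. Compute the first increment along a path that goes down, right and up, each time by $r$. Compute the second along a path that goes up, right and down. These paths cross disjoint sets of edges, and two distinct edges have covariance $-\cK(e,e')\cK(e',e)$. By \eqref{HS} the expectation is $O(1+\log^+(r/\rho))$, where $\rho$ is the distance between $\{x,x+r\}$ and $\{x',x'+r\}$. The mean of this bound is $O(1)$, which proves \eqref{var}.

Next consider the matrices $T_{JJ'}=u_J^{1/2}\,\mathsf k\,u_{J'}^{1/2}$, indexed by the edges in $Q$. Let $\|\cdot\|_{(p)}$ denote the Schatten norms. The kernel $\mathsf k$ is positive semidefinite, being a mixture of Gaussians. Therefore
\[
\|T_{JJ}\|_{(3)}^3=(\delta/r_J)^3\sum_{e,e',e''\in\operatorname{int}\hat J}\mathsf k(e,e')\mathsf k(e',e'')\mathsf k(e'',e)\le C.
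\]
Indeed, the sum over $e''$ is $O(1+\log^+(r_J/(\delta+|e-e'|)))$, the sum over $e'$ is then $O(r_J/\delta)$, and there are $O(r_J^2/\delta^2)$ choices of $e$. Factoring $T_{JJ'}$ through $\mathsf k^{1/2}$ and using H\"older's inequality gives the first bound in
\begin{equation}\label{schatten}
\|T_{JJ'}\|_{(3)}\le C,\qquad\qquad\|T_{JJ'}\|_{(3)}\le\|T_{JJ'}\|_{(2)}\le C\frac{\sqrt{r_Jr_{J'}}}{\operatorname{dist}(\hat J,\hat J')}.
\end{equation}
The second is obtained by summing the squares of the entries.

\textbf{Second step.} Fix a level $j$, and call the squares of level $j$ in $Q$ \emph{boxes}. A \emph{local variable} of a box $B$ is either $\zeta_J$ or $\zeta_J\zeta_{J'}-\E\zeta_J\zeta_{J'}$, where $\hat J,\hat J'\subset B$. Let $Y$ be a linear combination of local variables, such that the coefficients belonging to any one box have total modulus $O(4^{-j})$. We claim that
\begin{equation}\label{boxes}
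\|Y\|_q\le Cq^C2^{-j/4}.
\end{equation}
We may take $q$ even and, by convexity, assume that there is one variable $Y_B$ per box. Then $\E Y^q$ is at most $C^q$ times the mean of $|\E\prod_{i\le q}Y_{B_i}|$ over independent uniform boxes $B_1,\dots,B_q$. Put $R=2^{j/2}$. Call an index $i$ \emph{isolated} if $\operatorname{dist}(B_i,B_{i'})\ge R2^{-j}$ for all $i'\ne i$.

The product contains at most $2q$ factors $\zeta_J$. Consider the joint cumulant $\kappa$ of $n\ge2$ of them. Let $\iota$ be the number of isolated indices that contribute one of these $n$ factors, except that $\iota=0$ if they all come from the same index. We show that
\begin{equation}\label{cum}
|\kappa|\le(Cn)^nR^{-\iota}.
\end{equation}
Expanding the logarithm of $\E\exp(\sum_{e\in\m_1}f(e))=\det(\Id+(e^f-1)\cK)$ gives
\[
\kappa=(1+(-1)^n)\sum_{m=1}^n\frac{(-1)^{m-1}}m\sum_{(P_1,\dots,P_m)}\Tr(f_{P_1}\cK\cdots f_{P_m}\cK).
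\]
The inner sum is over ordered partitions of the $n$ factors, and $f_P$ is the product of the $f_J$ in $P$. There are at most $n^n$ terms in all. A term vanishes unless the factors in each part come from a single box. Choosing one square $J_i$ in each part $P_i$, we can bound the term by $C^n\Tr(T_{J_1J_2}\cdots T_{J_mJ_1})$. There are three cases.
\begin{itemize}
\item Suppose $\iota\ge1$. Then $m\ge2$ in every nonzero term, and the cycle leaves each of the $\iota$ isolated boxes at least once. By \eqref{schatten} the term is at most $C^nR^{-\iota}$. Here we use H\"older's inequality with $\|\cdot\|_{(3)}$ if $m\ge3$, and with $\|\cdot\|_{(2)}$ if $m=2$.
\item Suppose $\iota=0$ and $n\ge3$. Terms with $m\ge3$ are at most $C^n$, by \eqref{schatten}. If $m\le2$, some part $P$ has at least two factors. Summing over the smaller of their supports gives $\sum_e|f_P(e)|\le C^n$. As $\sum_{e'}u_J(e')\mathsf k(e,e')^2\le C$ for all $J$ and $e$, these terms are also at most $C^n$.
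\item Suppose $\iota=0$ and $n=2$. Then \eqref{cum} follows from \eqref{var}.
\end{itemize}

Now expand $\E\prod_iY_{B_i}$ in cumulants. There are at most $(2q)^{2q}$ partitions. Because of the centring, no block is a singleton, and no block consists of exactly the two factors of one $Y_{B_i}$. So every isolated index shares a block with another index. By \eqref{cum},
\[
\Big|\E\prod_iY_{B_i}\Big|\le(Cq)^{Cq}R^{-\#\{\text{isolated indices}\}}.
\]
If at least $q/2$ indices are isolated, this is at most $(Cq)^{Cq}2^{-jq/4}$. Otherwise, join two indices when their boxes are at distance less than $R2^{-j}$. The resulting graph contains a forest with $\lceil q/4\rceil$ edges. A union bound over such forests shows that this has probability at most $(Cq^2R^24^{-j})^{\lceil q/4\rceil}\le(Cq)^{Cq}2^{-jq/4}$. This proves \eqref{boxes}.

\textbf{Conclusion.} Put $\zeta_{(0)}=h_{(0)}$ and $\zeta_{(j)}=h_{(j)}-h_{(j-1)}$ for $j\ge1$. Then
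\[
S_k-S_{k-1}=I_{kk}+2\sum_{j<k}I_{jk},\qquad I_{jk}=\int\big(\zeta_{(j)}\zeta_{(k)}-\E\zeta_{(j)}\zeta_{(k)}\big)\,d\sigma.
\]
For $1\le j\le k$, \eqref{boxes} at level $j-1$ gives $\|I_{jk}\|_q\le Cq^C2^{-j/4}$.

For $j<k$ there is a second bound. The function $\zeta_{(j)}$ is constant on each of $O(4^j)$ squares $J$, and its value there has $L^{2q}$ norm at most $Cq^C$. For $j\ge1$ this follows from \eqref{cum} with $\iota=0$. For $j=0$ it follows from \eqref{height}, Khintchine's inequality and Lemma \ref{L:N}. Also $\|\int_J\zeta_{(k)}\,d\sigma\|_{2q}\le Cq^C2^{-k/4}$, by \eqref{boxes} at level $k-1$. Hence $\|I_{jk}\|_q\le Cq^C4^j2^{-k/4}$.

Use the first bound for $j>k/9$ and the second for $j\le k/9$, and sum over $j$.
\end{proof}

\subsection{The total area of the loops}

\begin{Lem}\label{L:area}
For every $s>0$, $\sup_\delta\E e^{-s\varphi^\delta}<\infty$ and $\E e^{-s\varphi}<\infty$. Under (CV), $\varphi^\delta\to\varphi$ in every $L^q$.
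\end{Lem}
\begin{proof}
We follow Nelson's argument \cite{Nel}. By \eqref{height},
\[
\varphi_k^\delta:=\E(S_k|\Gamma^\delta)=\int(N^\delta_{(k)}-\E N^\delta_{(k)})\,d\sigma,
\]
and $\varphi^\delta_{k_\delta}=\varphi^\delta$. Lemma \ref{L:N} gives $\E N^\delta_{(k)}\le C(k+1)$. Together with Lemma \ref{L:wick}, this yields, for $k\le k_\delta$,
\begin{equation}\label{nelson}
\varphi_k^\delta\ge-C_0(k+1),\qquad\|\varphi^\delta-\varphi_k^\delta\|_q\le Cq^C2^{-k/36}.
\end{equation}
Apply Markov's inequality with $q=2^{\eps k}$, where $\eps>0$ is a small constant. For all large $k$,
\[
\P\big(\varphi^\delta<-C_0(k+1)-1\big)\le(Cq^C2^{-k/36})^q\le\exp(-2^{\eps k}).
\]
This also holds for $k>k_\delta$, since the event is then empty. The uniform exponential moments follow.

For fixed $k$, Lemma \ref{L:N} gives $\varphi_k^\delta\to\varphi_k$ in every $L^q$. The second bound in \eqref{nelson} is uniform in $\delta$. So $(\varphi^\delta)$ is Cauchy in $L^q$, and its limit is $\lim_k\varphi_k$, which is $\varphi$ by \eqref{phi}. The bound on $\E e^{-s\varphi}$ follows from Fatou's lemma.
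\end{proof}

\end{document}
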